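# MaxCut in clique-free graphs: passing the exponent 5/8 and disproving the 3/4 conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_r$-free graph with $m$ edges has a cut of size at least $m/2+\Omega_r(m^{5/8+3/(64r-120)})$. This improves the best known bound for every $r\ge7$. In the other direction, we construct explicit $K_{145}$-free graphs whose largest cut has size $m/2+O(m^{8/11})$, and we lower this exponent to $7/10+\varepsilon$ for larger forbidden cliques. This disproves a conjecture of Alon, Bollobás, Krivelevich and Sudakov, and a conjecture of Carlson, Kolla, Li, Mani, Sudakov and Trevisan.

## 1. Introduction

The *surplus* $\mathrm{sp}(G)$ of a graph $G$ with $m$ edges is the size of its largest cut minus $m/2$. Let $\mathrm{sp}(m,K_r)$ be the minimum surplus of a $K_r$-free graph with $m$ edges. We write $\lambda(G)$ for the absolute value of the least adjacency eigenvalue of $G$.

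### Previous results

Alon [1] proved that $\mathrm{sp}(m,K_3)=\Theta(m^{4/5})$. Glock, Janzer and Sudakov [7] determined the corresponding exponent for every odd cycle. For cliques they proved

$$\mathrm{sp}(m,K_r)=\Omega_r\big(m^{\frac12+\frac3{4r-2}}\big).\tag{1}$$

They asked for an exponent greater than $1/2$ that does not depend on $r$. Jin, Milojević, Tomon and Zhang [10] obtained $0.51$, and Janzer, Tomon and Yip [9] obtained $0.55-o(1)$. The current record is $0.614-o(1)$, due to Yip [12]. Yip notes that numerical optimisation gives $0.616$, and that $5/8$ is a fundamental obstacle for that method.

The known upper bounds come from random and pseudorandom graphs, and have exponents above $3/4$. For example, Han, Ihringer and Van Maldeghem [8] showed that $\mathrm{sp}(m,K_4)=O(m^{7/9})$. Two conjectures express the belief that such graphs are essentially extremal.

* **Conjecture A** (Alon, Bollobás, Krivelevich and Sudakov [2]). For every $r$ there is $\varepsilon_r>0$ such that $\mathrm{sp}(m,K_r)=\Omega_r(m^{3/4+\varepsilon_r})$.
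* **Conjecture B** (Carlson et al. [4]). Every $K_r$-free $d$-degenerate graph with $m$ edges has surplus $\Omega_r(m/\sqrt d)$.

Conjecture A is described in [7] as perhaps the main conjecture in the area.

### New results

**Theorem 1.** For every $r\ge3$,
$$\mathrm{sp}(m,K_r)=\Omega_r(m^{\alpha_r}),\qquad\text{where}\quad \alpha_r=\frac{5r-9}{8r-15}=\frac58+\frac{3}{64r-120}.$$

This improves both (1) and the bound of [12] for every $r\ge7$. It equals (1) for $r=6$, and (1) remains better for $r\le5$.

**Theorem 2.** We have $\mathrm{sp}(m,K_{145})=O(m^{8/11})$. Moreover, for every $\varepsilon>0$ there is an $r$ such that $\mathrm{sp}(m,K_r)=O_\varepsilon(m^{7/10+\varepsilon})$. Conjectures A and B are false for every $r\ge145$.

Both theorems follow from results on the least eigenvalue.

**Theorem 3.** Every $K_r$-free graph $G$ with $n$ vertices and average degree $d$ satisfies $\lambda(G)^4=\Omega_r(d^2/n)$.

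**Theorem 4.** For every integer $\nu\ge1$ there is an integer $r_\nu$, with $r_1=145$, such that the following holds. For every power of two $k\ge2$ there is a $K_{r_\nu}$-free $d$-regular graph $G$ on $kd$ vertices with
$$d=(1-1/k)k^{5\nu}\qquad\text{and}\qquad \lambda(G)\le 2k^{2\nu}=O(d^{2/5}).$$

Sections 2 and 3 prove the lower bounds. Sections 4 and 5 prove the upper bounds and can be read independently.

### Tools

Let $G$ have $n$ vertices, $m$ edges and adjacency matrix $A$. A vector $x\in\{\pm1\}^n$ defines a cut of size $m/2-x^TAx/4$. Since $x^TAx$ is affine in each coordinate,

$$\min_{x\in[-1,1]^n}x^TAx=-4\,\mathrm{sp}(G).\tag{2}$$

Thus passing to an induced subgraph cannot increase the surplus, and

$$\mathrm{sp}(G)\le n\lambda(G)/4.\tag{3}$$

If $G$ has an edge, then $\mathrm{sp}(G)>0$ and $\lambda(G)\ge1$.

Besides Ramsey's theorem, we quote one result. By [7, Theorem 1.6], a $K_r$-free graph with $n$ vertices and average degree $d$ has surplus $\Omega_r(d^{r-1}/n^{r-3})$. Equivalently, for $r\ge3$, a $K_r$-free graph $H$ with $e$ edges and at most $n$ vertices satisfies

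$$\mathrm{sp}(H)=\Omega_r\big(e^{r-1}/n^{2r-4}\big).\tag{4}$$

## 2. The eigenvalue lower bound

The following inequality is the main new tool. Like the arguments in [10, 11], it uses the positivity of entrywise products of positive semidefinite matrices. It replaces the eigenvalue recursion and the repeated density increments of [10, 12].

**Lemma 5.** Let $G$ be an $n$-vertex graph, let $\lambda\ge1$, and suppose that $P=A+\lambda I\succeq0$. Let $f$ be a unit eigenvector of $P$ with eigenvalue $\theta>0$. Let $\tau\ge\theta$ and $h=P(P+\tau I)^{-1}\mathbf 1$. Then
$$\sum_y f_y^2h_y\le\frac12+\frac{\lambda^2}{2\theta}+\sqrt{\frac{9n\lambda^3}{2\theta\tau}}.$$

To see what this says, suppose that $G$ is $d$-regular and take $\tau=(d+\lambda)/3$. Then $h=\frac34\mathbf 1$, so every eigenvalue of $P$ below $\tau$ is $O(\lambda^3n/d)$.

*Proof.* Let $\theta_1,\dots,\theta_s$ be the positive eigenvalues of $P$, with orthonormal eigenvectors $\phi_1=f,\phi_2,\dots,\phi_s$. For each vertex $y$ put $v_y=(\sqrt{\theta_i}\,\phi_i(y))_{i\le s}$. Then $\langle v_y,v_z\rangle=P_{yz}$. Define
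$$L=\sum_yv_yv_y^T=\mathrm{diag}(\theta_1,\dots,\theta_s),\qquad B=\sum_yf_yv_yv_y^T.$$

The symmetric matrix $B$ satisfies

$$\sum_{i,j}B_{ij}^2\le\theta+\lambda^2,\qquad \sum_{i,j}\frac{B_{ij}^2}{\theta_j}\le\lambda.\tag{5}$$

Indeed, the first sum equals $\sum_{y,z}f_yf_zP_{yz}^2=\theta+\lambda^2-\lambda$. For the second, note that $B_{ij}/\sqrt{\theta_j}=\sum_yf_yv_y(i)\phi_j(y)$. By Bessel's inequality the sum is at most $\sum_{i,y}f_y^2v_y(i)^2=\lambda$.

Put $\kappa=\tau/\theta\ge1$, and define
$$\Gamma_{ij}=\frac{B_{ij}}{\kappa\theta_i+\theta_j},\qquad \gamma_{yz}=v_y^T\Gamma v_z .$$
Thus $\kappa L\Gamma+\Gamma L=B$. Let $\bar E$ be the set of ordered pairs of distinct non-adjacent vertices.

**Step 1: $\gamma$ is small on non-edges.** Consider the matrices
$$\xi_y=f_yv_yv_y^T-\Gamma v_yv_y^T-\kappa v_yv_y^T\Gamma,$$
with the Frobenius inner product. By the choice of $\Gamma$, we have $\sum_y\xi_y=0$.

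We have $\sum_y\|f_yv_yv_y^T\|^2=\lambda^2$. By (5) and the symmetry of $B$,
$$\sum_y\|\Gamma v_yv_y^T\|^2=\lambda\sum_{i,j}\theta_j\Gamma_{ij}^2\le\lambda^2,\qquad
\sum_y\|\kappa v_yv_y^T\Gamma\|^2=\lambda\sum_{i,j}\kappa^2\theta_i\Gamma_{ij}^2\le\lambda^2.$$
Hence $\sum_y\|\xi_y\|^2\le9\lambda^2$.

If $(y,z)\in\bar E$, then $v_y\perp v_z$. Expand $\langle\xi_y,\xi_z\rangle$ using $\langle ab^T,cd^T\rangle=\langle a,c\rangle\langle b,d\rangle$. Only two of the nine terms survive, and we get
$$\langle\xi_y,\xi_z\rangle=\kappa(\gamma_{yz}^2+\gamma_{zy}^2).$$

Both $P$ and the Gram matrix of the $\xi_y$ are positive semidefinite, so $\sum_{y,z}P_{yz}\langle\xi_y,\xi_z\rangle\ge0$. Subtracting $\|\sum_y\xi_y\|^2=0$ gives
$$0\le\sum_{y,z}(P_{yz}-1)\langle\xi_y,\xi_z\rangle=(\lambda-1)\sum_y\|\xi_y\|^2-2\kappa\sum_{(y,z)\in\bar E}\gamma_{yz}^2 .$$
So $\sum_{\bar E}\gamma_{yz}^2\le9\lambda^3/(2\kappa)$. By Cauchy–Schwarz,

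$$\sum_{(y,z)\in\bar E}f_y\gamma_{yz}\le\sqrt{\frac{9n\lambda^3}{2\kappa}}.\tag{6}$$

**Step 2: a lower bound for the same sum.** Let $J$ be the all-ones matrix. The indicator matrix of $\bar E$ is $J-P+(\lambda-1)I$. So the left side of (6) equals $S_1-S_2+(\lambda-1)S_3$, where
$$S_1=\sum_{y,z}f_y\gamma_{yz},\qquad S_2=\sum_{y,z}f_yP_{yz}\gamma_{yz},\qquad S_3=\sum_yf_y\gamma_{yy}.$$

We have $\sum_yf_yv_y=(\sqrt\theta,0,\dots,0)$ and $B_{1j}=\sqrt{\theta\theta_j}\sum_yf_y^2\phi_j(y)$. Since $\kappa\theta_1=\tau$,
$$S_1=\sqrt\theta\sum_j\frac{B_{1j}}{\tau+\theta_j}\sqrt{\theta_j}\,\langle\phi_j,\mathbf 1\rangle=\theta\sum_yf_y^2h_y.$$

Using $\kappa\ge1$, the symmetry of $B$ and (5),
$$S_2=\sum_yf_yv_y^T\Gamma Lv_y=\sum_{i,j}\frac{\theta_jB_{ij}^2}{\kappa\theta_i+\theta_j}\le\sum_{i,j}\frac{\theta_jB_{ij}^2}{\theta_i+\theta_j}=\frac12\sum_{i,j}B_{ij}^2\le\frac{\theta+\lambda^2}2 .$$

Finally, $S_3=\sum_{i,j}B_{ij}\Gamma_{ij}\ge0$. Substituting into (6) and dividing by $\theta$ proves the lemma. ∎

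### Proof of Theorem 3

We may assume that $G$ has an edge. Put $\lambda=\lambda(G)\ge1$, and suppose for a contradiction that $\lambda^4\le\eta d^2/n$, where $\eta>0$ is sufficiently small in terms of $r$. We keep the number $\lambda$ fixed when passing to induced subgraphs, so $P=A+\lambda I$ remains positive semidefinite.

**Step 1: passing to a nearly regular subgraph.** Replace $G$ by an induced subgraph of maximum average degree. This does not decrease $d^2/n$, and the minimum degree is now at least $d/2$.

For $S\subseteq V=V(G)$, put $W(S)=\mathbf 1_S^TP\mathbf 1_S$. Every row sum of $P$ is at least $W(V)/(2n)$. The Cauchy–Schwarz inequality $W(S)W(V)\ge(\mathbf 1_S^TP\mathbf 1)^2$ therefore gives

$$W(S)\ge\frac{|S|^2}{4n^2}W(V).\tag{7}$$

Let $\epsilon=10^{-4}$, and choose a nonempty $S$ minimising $W(S)/|S|^{2+\epsilon}$. Put $N=|S|$ and $D=W(S)/N$. Comparing $S$ with $V$ and using (7), we get $N\ge4^{-1/\epsilon}n$ and $D\ge Nd/(4n)$.

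Let $\Delta\ge D$ be the largest row sum of the principal submatrix $P[S]$. Since $d\le n$, for $\eta'=16\cdot4^{1/\epsilon}\eta$ we have

$$\lambda^4\le\eta'\Delta^2/N\qquad\text{and}\qquad\lambda^4\le\eta'D\le\eta'\Delta.\tag{8}$$

Delete from $S$ a vertex of row sum $\Delta$. By the choice of $S$,
$$W(S)-2\Delta+\lambda\ge(1-1/N)^{2+\epsilon}W(S)\ge W(S)-(2+\epsilon)D.$$
As $\lambda\le\epsilon D$ by (8), it follows that $\Delta\le(1+\epsilon)D$.

From now on, $A$ and $P$ refer to $G[S]$. We have
$$0\preceq P\preceq\Delta I,\qquad \mathbf 1^TP\mathbf 1\ge(1-\epsilon)N\Delta .$$

**Step 2: large eigenvalues carry much of $\operatorname{tr}P^2$.** Put $\tau=\Delta/3$, $h=P(P+\tau I)^{-1}\mathbf 1$ and $g=\frac34\mathbf 1-h$. For $0\le x\le\Delta$,
$$\Big(\frac34-\frac x{x+\tau}\Big)^2=\Big(\frac{\Delta-x}{4x+4\Delta/3}\Big)^2\le1-\frac x\Delta .$$
Hence $\|g\|^2\le\mathbf 1^T(I-P/\Delta)\mathbf 1\le\epsilon N$, and so $\sum_y|g_y|\le N/100$.

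Let $f$ be a unit eigenvector of $P$ whose eigenvalue $\theta$ satisfies $\Delta/(4\lambda)\le\theta\le\tau$. By Lemma 5 and (8),
$$\sum_yf_y^2h_y\le\tfrac12+2\eta'+\sqrt{54\eta'}\le\tfrac58 .$$
Thus $\sum_yf_y^2|g_y|\ge1/8$. Multiply by $\theta^2$ and sum over the members of an orthonormal eigenbasis with eigenvalue in this range. Since $(P^2)_{yy}\le\Delta+\lambda^2\le2\Delta$, we obtain
$$\sum_{\Delta/(4\lambda)\le\theta_i\le\tau}\theta_i^2\le8\sum_y|g_y|\,(P^2)_{yy}\le0.16\,N\Delta .$$

The eigenvalues below $\Delta/(4\lambda)$ contribute at most $\frac{\Delta}{4\lambda}\operatorname{tr}P=N\Delta/4$ to $\operatorname{tr}P^2$. On the other hand, $\operatorname{tr}P^2\ge\mathbf 1^TP\mathbf 1\ge(1-\epsilon)N\Delta$. Therefore $\sum_{\theta_i>\tau}\theta_i^2\ge N\Delta/2$, and so $\operatorname{tr}P^3\ge N\Delta^2/6$.

**Step 3: a dense neighbourhood.** By (8),
$$\operatorname{tr}A^3=\operatorname{tr}P^3-3\lambda\operatorname{tr}A^2-\lambda^3N\ge N\Delta^2/12 .$$
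So some neighbourhood in $G[S]$ induces a graph $H$ with at most $\Delta$ vertices and at least $\Delta^2/24$ edges. By (4), $\mathrm{sp}(H)=\Omega_r(\Delta^2)$. By (3) and (8), $\mathrm{sp}(H)\le\lambda\Delta/4\le\eta'\Delta^2$. This is a contradiction for small $\eta$. ∎

## 3. From eigenvalues to cuts

The vertex deletion in the next proof is the transference principle of Janzer, Tomon and Yip [9, Theorem 1.8]. We include the short argument.

**Lemma 6.** If $H$ is a $K_r$-free graph with $e>0$ edges, at most $n$ vertices and maximum degree at most $\Delta$, then
$$\mathrm{sp}(H)=\Omega_r\big(e^{3/2}n^{-3/4}\Delta^{-1}\big).$$

*Proof.* Put $\mu=8\Delta\,\mathrm{sp}(H)/e$. Let $x$ minimise $x^T(A+\mu I)x$ on $[-1,1]^{V(H)}$, and let $T=\{y:|x_y|=1\}$. The minimum is at most $0$, so (2) gives
$$\mu|T|\le\mu\|x\|^2\le-x^TAx\le4\,\mathrm{sp}(H).$$
Thus $|T|\le e/(2\Delta)$, and $H-T$ has at least $e/2$ edges.

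The coordinates of $x$ outside $T$ lie in $(-1,1)$. By minimality, the Hessian in these coordinates is positive semidefinite, which means that $\lambda(H-T)\le\mu$. Theorem 3 now gives $\mu^4=\Omega_r(e^2/n^3)$, and the lemma follows. ∎

### Proof of Theorem 1

Write $\alpha=\alpha_r$, so that $5/8<\alpha\le2/3$. Let $G$ be $K_r$-free with $m$ edges and no isolated vertices. Suppose that $s=\mathrm{sp}(G)\le\eta m^\alpha$, where $\eta>0$ is sufficiently small in terms of $r$.

Order the vertices by decreasing degree, and put $n_0=\lceil m^{4\alpha-2}\rceil$. Let $V_0$ consist of the vertices in positions at most $n_0$. For $i\ge1$, let $V_i$ consist of the vertices with positions in $(2^{i-1}n_0,2^in_0]$.

A direct calculation gives $(r-1)-(2r-4)(4\alpha-2)=\alpha$. So (4), applied to $G[V_0]$, yields
$$s=\Omega_r\big((e(V_0)/m)^{r-1}m^\alpha\big).$$
For $i\ge1$, the set $V_i$ has at most $2^{i-1}n_0$ vertices, each of degree at most $2m/(2^{i-1}n_0)$. So Lemma 6 yields
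$$s=\Omega_r\big((e(V_i)/m)^{3/2}\,2^{i/4}m^\alpha\big).$$
If $V_i$ is nonempty, then $2^i\le4m$, and so $s\le\eta m^{5/6}\le2\eta\,2^{-i/6}m$. For small $\eta$, these three estimates show that every nonempty $V_i$ satisfies
$$e(V_i)+2s\le\delta\,2^{-i/6}m,\qquad\text{where }\delta=10^{-3}.$$

For nonempty $V_i,V_j$ with $i<j$, apply (2) to $x=t\mathbf 1_{V_i}-\mathbf 1_{V_j}$ with $t=2^{-(j-i)/12}$. This gives
$$e(V_i,V_j)\le t\,e(V_i)+\frac{e(V_j)+2s}{t}\le2\delta\,2^{-(i+j)/12}m .$$
Summing over all parts and pairs of parts,
$$m\le\delta m\Big(\sum_{i\ge0}2^{-i/12}\Big)^2<18^2\delta m<m,$$
a contradiction. ∎

## 4. The construction

Fix $\nu\ge1$ and a power of two $k\ge2$. Let $q=k^\nu$ and $K=\mathbb F_k\subseteq F=\mathbb F_q$. Squaring is an additive bijection of $F$, and we denote its inverse by $\sqrt{\ \cdot\ }$. Put $\psi(w)=(-1)^{\mathrm{Tr}_{F/\mathbb F_2}(w)}$. Then $\psi(w^2)=\psi(w)$, and the additive characters of $F$ are the maps $w\mapsto\psi(sw)$ with $s\in F$.

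The construction rests on the following identity, valid in characteristic two:

$$(sa+tb)(x+sz)+(sb+tc)(y+tz)=s(ax+by)+t(bx+cy)+s^2az+t^2cz.\tag{9}$$

The left side is a sum of only two products, which will control the least eigenvalue. The right side is additive in $(s,t)$, which allows us to define a graph. The term $t^2cz$ will exclude large cliques.

### Definition

A *point* is a tuple $p=(u,a,b,x,y)\in F^5$. To each point we attach two further coordinates,
$$c=u^4,\qquad z=u^{11}.$$
For two points $p,p'$, a hat denotes the sum of corresponding coordinates. For example, $\hat a=a+a'$, $\hat c=\hat u^4$ and $\hat z=u^{11}+u'^{11}$.

Define symmetric functions $g_1,g_2$ on pairs of points as follows. If $u\ne u'$, put
$$g_1(p,p')=\frac{\hat a\hat x+\hat b\hat y}{\hat u}+\sqrt{\frac{\hat a\hat z}{\hat u}},\qquad
g_2(p,p')=\frac{\hat b\hat x+\hat c\hat y}{\hat u}+\sqrt{\frac{\hat c\hat z}{\hat u}}.$$
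If $u=u'$, including the case $p=p'$, put
$$g_1(p,p')=aa'+bb'+xx'+yy',\qquad g_2(p,p')=0.$$

Let $\pi:F\to K$ be an additive map, to be chosen later, and put
$$\ell(p,p')=\mathrm{Tr}_{F/K}\big(g_1(p,p')\big)+\pi\big(g_2(p,p')\big).$$
Let $U$ be the set of points with $\ell(p,p)\ne0$. Since $\ell(p,p)=\mathrm{Tr}_{F/K}\big((a+b+x+y)^2\big)$, the set $U$ does not depend on $\pi$, and $|U|=(1-1/k)q^5$.

The graph $G_\pi$ has vertex set $U\times K$, with
$$(p,\sigma)\sim(p',\sigma')\quad\Longleftrightarrow\quad\sigma+\sigma'=\ell(p,p').$$
There are no loops, by the definition of $U$. Each vertex has exactly one neighbour in $\{p'\}\times K$ for each $p'\in U$. So $G_\pi$ is regular of degree $d=|U|$ and has $kd$ vertices.

### The least eigenvalue

We split the adjacency matrix by characters, as is standard for abelian covers of graphs (see [5]). The vectors $w_p$ below are of the type used for Steiner equiangular tight frames [6].

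**Lemma 7.** For every additive $\pi$, we have $\lambda(G_\pi)\le2q^2$.

*Proof.* For each additive character $\chi$ of $K$, the functions of the form $f(p)\chi(\sigma)$ form an invariant subspace of the adjacency operator. The operator acts on it by the matrix
$$M_\chi=\big(\chi(\ell(p,p'))\big)_{p,p'\in U}.$$
These subspaces span all functions on $U\times K$. If $\chi$ is trivial, then $M_\chi$ is the all-ones matrix, which is positive semidefinite.

Suppose that $\chi$ is nontrivial. Then $\chi(\mathrm{Tr}_{F/K}(w))=\psi(sw)$ for some $s\ne0$, and $\chi(\pi(w))=\psi(tw)$ for some $t\in F$. So $M_\chi$ is a principal submatrix of
$$M=\big(\psi(sg_1(p,p')+tg_2(p,p'))\big)_{p,p'\in F^5}.$$
It suffices to prove that $M\succeq-2q^2I$.

To each point $p$ associate the two vectors
$$X=(sa+tb,\ sb+tc),\qquad Y=(x+sz,\ y+tz)$$
in $F^2$. Since $s\ne0$, the triple $(u,X,Y)$ determines $p$. For $u\ne u'$, we use $\psi(w)=\psi(w^2)$ to remove the square roots and then apply (9) to the hatted variables. This gives
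$$M_{pp'}=\psi(\hat X\cdot\hat Y/\hat u).$$

Define $w_p\in\mathbb R^{F^2\times F^2}$ by
$$w_p(\xi,\zeta)=\begin{cases}\psi(Y\cdot\xi)&\text{if }\zeta=X+u\xi,\\0&\text{otherwise.}\end{cases}$$
Then
$$\langle w_p,w_{p'}\rangle=\sum_{\xi\in F^2:\ \hat u\xi=\hat X}\psi(\hat Y\cdot\xi).$$
If $u\ne u'$, this equals $M_{pp'}$. If $u=u'$, it equals $q^2$ when $p=p'$ and $0$ otherwise. Hence
$$M=\big(\langle w_p,w_{p'}\rangle\big)_{p,p'}-q^2I+\bigoplus_{u\in F}H,$$
where $H$ is the $q^4\times q^4$ matrix with entries $\psi(s(aa'+bb'+xx'+yy'))$. The first term is a Gram matrix. The matrix $H$ is symmetric with $H^2=q^4I$, so $H\succeq-q^2I$. Thus $M\succeq-2q^2I$. ∎

## 5. Cliques in the construction

A *layer* is the set of vertices with a given value of $u$. Within a layer we use a rank argument like the one for the orthogonality graphs of Alon and Krivelevich [3].

**Lemma 8.** A clique of $G_\pi$ has at most $4\nu+2$ vertices in each layer.

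*Proof.* Let the vertices $(p_i,\sigma_i)$ form a clique within one layer. Consider the matrix over $K$ with entries
$$\mathrm{Tr}_{F/K}(a_ia_j+b_ib_j+x_ix_j+y_iy_j)+\sigma_i+\sigma_j .$$
Its off-diagonal entries vanish and its diagonal entries are nonzero, so it has full rank. The trace term is a $K$-bilinear form on $F^4\cong K^{4\nu}$, so the rank is at most $4\nu+2$. ∎

It remains to bound the number of layers that a clique can meet.

### 5.1 A rank tool

Let $Q,Q'$ be sets of $R$ vertices, each meeting $R$ different layers, and let $E\subseteq\{0,\dots,R-1\}$. Write $u(v)$ for the first coordinate of a vertex $v$. Put
$$W=\Big\{\mu\in F^Q:\ \sum_{v\in Q}\mu(v)\,u(v)^j=0\text{ for all }j\in E\Big\},$$
where $u^0=1$. Define $W'\subseteq F^{Q'}$ in the same way.

The *$E$-rank* of a function $\Phi:Q\times Q'\to F$ is the rank of the bilinear form $\sum_{v,v'}\mu(v)\Phi(v,v')\mu'(v')$ on $W\times W'$. It is subadditive and has the following two properties.

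**(R1)** A product $\varphi(v)\varphi'(v')$ has $E$-rank at most $1$. It has $E$-rank $0$ if $\varphi=u^j$ or $\varphi'=u'^j$ for some $j\in E$.

**(R2)** If $D<R$ and $Z\subseteq\{0,\dots,D\}$, then the $E$-rank of $\sum_{j\in Z}u^ju'^{D-j}$ equals the number of $j\in Z$ with $j\notin E$ and $D-j\notin E$.

Property (R1) is immediate. For (R2), the functionals $\mu\mapsto\sum_v\mu(v)u(v)^j$ with $0\le j<R$ are linearly independent by Vandermonde's determinant. So those with $j\notin E$ form a coordinate system on $W$, and likewise on $W'$. In these coordinates, the matrix of the form has a $1$ in position $(j,D-j)$ for each $j$ counted in (R2), and zeros elsewhere.

### 5.2 The explicit example

**Lemma 9.** Let $\nu=1$ and $\pi(w)=\sqrt w$. Then no clique of $G_\pi$ meets $25$ layers.

*Proof.* Suppose that $Q=Q'$ is a clique of $25$ vertices in distinct layers. Any two distinct vertices of $Q$ satisfy $\hat\sigma=g_1+\sqrt{g_2}$. Raise this to the fourth power, multiply by $\hat u^4$, and use $\hat c=\hat u^4$. We obtain

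$$\hat u^7\hat z=\big(\hat a^4\hat x^4+\hat b^4\hat y^4+\hat u^2\hat b^2\hat x^2\big)+\big(\hat u^2\hat z^2\hat a^2+\hat u^2\hat c^2\hat y^2+\hat u^4\hat\sigma^4\big).\tag{10}$$

This also holds when the two vertices coincide, since then every hatted quantity is zero.

Take $E=\{0,2,4,8,10,22,24\}$. Expand the right side of (10) into products $\varphi(v)\varphi'(v')$, using $\hat a^2=a^2+a'^2$, $\hat a^4=a^4+a'^4$, and so on.

* In each term of $\hat u^2\hat z^2\hat a^2$, the factor not involving the coordinate $a$ is one of $1,u^2,u^{22},u^{24}$, or a primed version of these.
* In each term of $\hat u^2\hat c^2\hat y^2$, the factor not involving $y$ is likewise one of $1,u^2,u^8,u^{10}$.
* In each term of $\hat u^4\hat\sigma^4$, the factor not involving $\sigma$ is likewise $1$ or $u^4$.

So the second bracket of (10) has $E$-rank $0$ by (R1). Up to terms of $E$-rank $0$, the first bracket equals
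$$a^4x'^4+x^4a'^4+b^4y'^4+y^4b'^4+(u^2+u'^2)(b^2x'^2+x^2b'^2).$$
This is a sum of eight products, so the right side of (10) has $E$-rank at most $8$.

The left side of (10) is
$$(u+u')^7(u^{11}+u'^{11})=\sum_{j\in\{0,\dots,7\}\cup\{11,\dots,18\}}u^ju'^{18-j}.$$
The indices counted in (R2) are $1,3,5,6,7,11,12,13,15,17$. So the left side has $E$-rank $10$, a contradiction. ∎

By Lemmas 8 and 9, this graph has clique number at most $6\cdot24=144$. Together with Lemma 7, this proves Theorem 4 for $\nu=1$.

### 5.3 General $\nu$

For vertices $v=(p,\sigma)$ and $v'=(p',\sigma')$, write $g_2(v,v')=g_2(p,p')$.

**Lemma 10.** Let $Q,Q'$ be sets of $17$ vertices each, lying in $34$ distinct layers. There are no functions $\beta:Q\to F$ and $\beta':Q'\to F$ such that $g_2(v,v')=\beta(v)+\beta'(v')$ on $Q\times Q'$.

*Proof.* Squaring such an identity and multiplying by $\hat u^2$ would give
$$\hat u^5\hat z=\hat b^2\hat x^2+\hat c^2\hat y^2+\hat u^2\big(\beta(v)^2+\beta'(v')^2\big).$$
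Take $E=\{0,2,8\}$. By (R1), the right side equals $b^2x'^2+x^2b'^2$ up to terms of $E$-rank $0$. So it has $E$-rank at most $2$. The left side is
$$\sum_{j\in\{0,1,4,5,11,12,15,16\}}u^ju'^{16-j},$$
which has $E$-rank $6$ by (R2). This is a contradiction. ∎

**Proof of Theorem 4 for $\nu\ge2$.** Put $\rho=10\nu+4$. Call a set of $\rho$ vertices in distinct layers *free* if the $\binom\rho2$ values of $g_2$ on its pairs are linearly independent over $\mathbb F_2$. This notion does not depend on $\pi$.

Choose $\pi$ uniformly at random among the $\mathbb F_2$-linear maps $F\to K$. On a free set, the values $\pi(g_2(v,v'))$ are independent and uniform in $K$. So a free set is a clique with probability $k^{-\binom\rho2}$. There are at most $k^{5\nu+1}$ vertices, so the expected number of free cliques is at most
$$k^{(5\nu+1)\rho-\binom\rho2}=k^{-\rho/2}<1.$$
Fix a map $\pi$ for which there is no free clique.

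By Ramsey's theorem, there is $R=R(\nu)$ with the following property. Every colouring of the $\rho$-subsets of an $R$-set with $2^{\binom\rho2}$ colours has a set of size $17\rho$ all of whose $\rho$-subsets have the same colour.

Suppose that $v_1,\dots,v_R$ form a clique and lie in distinct layers. No $\rho$ of these vertices form a free set. So for each $i_1<\dots<i_\rho$ there is a nonempty set $\mathcal C$ of pairs from $\{1,\dots,\rho\}$ with

$$\sum_{\{j,l\}\in\mathcal C}g_2(v_{i_j},v_{i_l})=0.\tag{11}$$

Colour $\{i_1,\dots,i_\rho\}$ by one such $\mathcal C$. We obtain $17\rho$ vertices all of whose $\rho$-subsets satisfy (11) with the same $\mathcal C$. Split them into consecutive blocks $Q_1,\dots,Q_\rho$ of size $17$.

Choose $\{j,l\}\in\mathcal C$, and fix one vertex in each block other than $Q_j$ and $Q_l$. Apply (11) to these fixed vertices together with arbitrary $v\in Q_j$ and $v'\in Q_l$. Every term other than $g_2(v,v')$ depends on at most one of $v$ and $v'$. So $g_2(v,v')$ has the form $\beta(v)+\beta'(v')$ on $Q_j\times Q_l$, contradicting Lemma 10.

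Every clique therefore meets fewer than $R$ layers. By Lemma 8, $G_\pi$ is $K_{r_\nu}$-free for $r_\nu=(4\nu+2)R$, which does not depend on $k$. Lemma 7 gives the eigenvalue bound. ∎

### 5.4 Proof of Theorem 2

Fix $\nu$, and let $G_j$ be the graph from Theorem 4 with $k=2^j$. Its number of edges $m_j$ satisfies
$$k^{10\nu+1}/8\le m_j\le k^{10\nu+1}/2 .$$
By (3),
$$\mathrm{sp}(G_j)\le k^{7\nu+1}/2=O\big(m_j^{(7\nu+1)/(10\nu+1)}\big).$$

The ratios $m_{j+1}/m_j$ lie between $2^{10\nu-1}$ and $2^{10\nu+3}$. So any $m$ can be written greedily as a sum in which each $m_j\le m$ occurs $O_\nu(1)$ times, plus a remainder less than $m_1$. Take the corresponding disjoint union of copies of the $G_j$, with a matching for the remainder. Surplus is additive over disjoint unions, so summing a geometric series gives
$$\mathrm{sp}(m,K_{r_\nu})=O_\nu\big(m^{(7\nu+1)/(10\nu+1)}\big).$$
The exponent equals $8/11$ for $\nu=1$, and it tends to $7/10$ as $\nu\to\infty$.

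Since $8/11<3/4$, Conjecture A fails for every $r\ge145$. For $\nu=1$, the graphs $G_j$ are $K_{145}$-free and $d$-regular, hence $d$-degenerate, with $d\to\infty$. By (3), their surplus is $O(m_jd^{-3/5})$. So Conjecture B also fails for every $r\ge145$. ∎

## 6. What remains open

For every $\varepsilon>0$, all sufficiently large $r$, and all $m$ sufficiently large in terms of $r$ and $\varepsilon$, we have shown that
$$m^{5/8}\le\mathrm{sp}(m,K_r)\le m^{7/10+\varepsilon}.$$
We do not determine the limiting exponent. We also do not determine the least $r$ for which Conjecture A fails; it lies between $4$ and $145$.
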